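\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{The maximal hypergraph chromatic number:\\ the Erd{\H o}s conjecture for triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $m(n,r)$ and $m_c(n,r)$ be the least numbers of edges in an $n$-uniform hypergraph whose chromatic number, respectively list chromatic number, exceeds $r$. Cherkashin and Petrov showed that $m(n,r)/r^n$ and $m_c(n,r)/r^n$ converge for each fixed $n$. We prove that
\[
m(3,r)=m_c(3,r)=\binom{2r+1}{3}
\]
for all large $r$, and that only the complete hypergraph is extremal. This settles the remaining case of a conjecture of Erd{\H o}s. For every $n$ we also prove that the two limits are equal and lie between $n/17$ and $Cn^2\ln n$.
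\end{abstract}

\section{Introduction}

An \textit{$n$-graph} $H=(V,E)$ is a finite set $V$ of vertices together with a family $E$ of its $n$-element subsets, the edges. A set of vertices is \textit{independent} if it contains no edge, and a coloring of $V$ is \textit{proper} if all color classes are independent. We write $m(n,r)$ for the least number of edges in an $n$-graph that has no proper coloring in $r$ colors.

Throughout, $n\geqslant2$ is fixed and $r$ is large; other regimes are surveyed in~\cite{RC}. Confirming a conjecture of Alon~\cite{Alon}, Cherkashin and Petrov~\cite{CP} proved that the limit
\[
L_n=\lim_{r\to\infty}\frac{m(n,r)}{r^n}
\]
exists and is finite and positive. Its value was known only for graphs, where $m(2,r)=\binom{r+1}2$.

\subsection{Upper bounds}

The complete $n$-graph on $(n-1)r+1$ vertices gives
\[
m(n,r)\leqslant\binom{(n-1)r+1}{n}.
\]
Erd{\H o}s~\cite{Erdos} conjectured that equality holds for $r>r_0(n)$. Alon~\cite{Alon} refuted this for large $n$ by means of Tur\'an systems, and known Tur\'an systems refute it for every $n\geqslant4$ (see~\cite{CP,Sid95}). The case $n=3$ remained open. We prove the conjecture in this case (Theorem~\ref{exact}). Some threshold $r_0$ is necessary, as the Fano plane shows for $r=2$.

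For large $n$, Akolzin and Shabanov~\cite{AS} obtained $L_n=O(n^3\ln n)$. Theorem~\ref{large} saves a factor of $n$:
\[
L_n=O(n^2\ln n).
\]

\subsection{Lower bounds}

Alon's argument~\cite{Alon} bounds $L_n$ from below by an absolute constant, and the method of Pluh\'ar~\cite{Pl} gives $L_n\geqslant c\sqrt n$. The best previous estimate, $L_n\geqslant cn/\ln n$, is from~\cite{AS}. Theorem~\ref{large} removes the logarithm:
\[
L_n\geqslant n/17.
\]
For $n=3$ the record was Cherkashin's bound~\cite{Ch}
\[
L_3\geqslant 4/e^2=0.54\ldots
\]
The true value is $4/3$ (Theorem~\ref{limit}).

\subsection{List colorings}

Suppose that each vertex $v$ has a list $L(v)$ of colors. The \textit{list chromatic number} is the least $r$ such that, whenever all lists have size $r$, some proper coloring gives each vertex a color from its list. Let $m_c(n,r)$ be the least number of edges in an $n$-graph with list chromatic number above $r$. Clearly $m_c(n,r)\leqslant m(n,r)$.

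It is proved in~\cite{CP} that $L_n^c=\lim_{r\to\infty} m_c(n,r)/r^n$ also exists and is finite and positive. It is noted there that whether $m_c$ and $m$ always coincide is unknown. We show that $L_n^c=L_n$ for every $n$ (Theorem~\ref{same}), and that $m_c(3,r)=m(3,r)$ for large $r$ (Theorem~\ref{exact}).

\paragraph{Structure of the paper.} Section~2 contains a sharp estimate for independent sets in $3$-graphs, which determines $L_3$. In Section~3 we compare the two limits and prove the exact result, directly for list colorings. Section~4 deals with large $n$, and Section~5 lists what remains open. Apart from the two limit theorems of~\cite{CP}, we use only Hall's theorem and standard probabilistic tools~\cite{AlSp}.

\section{Colorings}

Let $d(x)$ be the degree of a vertex $x$. For $x\ne y$ let $d(x,y)$ be the number of edges containing both, and put $d(x,x)=0$. Denote by $\kappa(H)$ the largest number of edges that meet one independent set of $H$.

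Let $H$ have $m(n,r)$ edges and no proper $r$-coloring. After the deletion of an independent set it has no proper $(r-1)$-coloring, so $\kappa(H)\leqslant m(n,r)-m(n,r-1)$. Summation over $r$ shows that the lower limit of this difference, divided by $r^{n-1}$, is at most $nL_n$. Hence for infinitely many $r$ there are $n$-graphs $H$ with
\begin{equation}\label{extremal}
|E(H)|=(L_n+o(1))r^n,\qquad \kappa(H)\leqslant(nL_n+o(1))r^{n-1}.
\end{equation}
So we need lower bounds on $\kappa$.

We start with an inequality for weighted independent sets. It is of the same kind as the Caro--Tuza bound~\cite{CT}, and its proof follows the optimization idea of Motzkin and Straus~\cite{MS}. We write $w(I)=\sum_{x\in I}w_x$.

\begin{lemma}\label{poly}
Let $G$ be a graph and $H$ a $3$-graph on the same set $V$. Let $w_x>0$ and $p_x\geqslant0$ for $x\in V$. Then some set $I\subset V$ contains no edge of $G$ or $H$ and satisfies $w(I)\geqslant Q(p)$, where
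\[
Q(p)=\sum_xw_x\Bigl(p_x-\frac{p_x^2}4\Bigr)-\frac12\sum_{xy\in E(G)}(w_xw_y)^{1/2}p_xp_y-\frac12\sum_{xyz\in E(H)}(w_xw_yw_z)^{1/3}p_xp_yp_z.
\]
\end{lemma}

\begin{proof}
We use induction on $|V|$, the empty set being trivial. Call a set \textit{free} if it contains no edge of $G$ or $H$. Consider all triples $(G',H',p')$ on $V$ such that every set free for $(G',H')$ is free for $(G,H)$. The quantity $Q$ attains a maximum on these triples, and we may assume that $(G,H,p)$ is a maximizer. If some $p_x$ is zero, delete $x$ and apply induction. So let all $p_x$ be positive. Then $\nabla Q(p)=0$.

No edge of $H$ contains an edge of $G$, since deleting such a triple would increase $Q$. If $y\neq z$ are not adjacent in $G$, we may add $yz$ to $G$ and delete all triples containing it. This cannot increase $Q$, so
\[
\sum_{u:\,uyz\in E(H)}(w_uw_yw_z)^{1/3}p_u\leqslant(w_yw_z)^{1/2}.
\]
Consequently, for all $y,z$, whether equal, adjacent or non-adjacent,
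\begin{equation}\label{hess}
\partial_y\partial_zQ(p)\geqslant-\tfrac12(w_yw_z)^{1/2}.
\end{equation}

Take $x$ of maximal weight, and let $B$ consist of $x$ and its neighbors in $G$. Put
\[
a=\frac12\sum_{y\in B}(w_xw_y)^{1/2}p_y,\qquad b=\frac12\sum_{yz:\,xyz\in E(H)}(w_xw_yw_z)^{1/3}p_yp_z.
\]
The equation $\partial_xQ(p)=0$ says that $a+b=w_x$. Let $q$ be equal to $p$ on $B$ and to $0$ elsewhere. In the Taylor expansion of $Q(p-q)$ at $p$, the linear term vanishes and the cubic term is non-negative. By~\eqref{hess},
\[
Q(p-q)\geqslant Q(p)-\frac14\Bigl(\sum_{y\in B}w_y^{1/2}p_y\Bigr)^2=Q(p)-\frac{a^2}{w_x}\geqslant Q(p)-a.
\]
Now delete $B$ and add to $G$ all remaining pairs $yz$ with $xyz\in E(H)$. The new pairs lower $Q$ by at most $b$, because $(w_yw_z)^{1/2}\leqslant(w_xw_yw_z)^{1/3}$. By induction the new system has a free set of weight at least $Q(p)-a-b=Q(p)-w_x$. Adding $x$ to it gives the required set.
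\end{proof}

The main statement of this section says that complete $3$-graphs are, asymptotically, the only minimizers of $\kappa$.

\begin{theorem}\label{cover}
Consider a sequence of $3$-graphs $H$ and real numbers $\sigma\to\infty$ such that
\[
\kappa(H)\leqslant(1+o(1))\sigma^2,\qquad 6|E(H)|\geqslant(1-o(1))\sigma^3.
\]
Then $6|E(H)|=(1+o(1))\sigma^3$, and some set of $(1+o(1))\sigma$ vertices contains all but $o(\sigma^3)$ edges of $H$.
\end{theorem}

We first replace $\kappa$ by degree sums. An edge has at most two vertices in an independent set, so the degree sum of such a set is at most $2\kappa(H)$. Let $Z$ be the set of vertices of degree at most $D$, where $D\geqslant1$. Select each vertex of $Z$ independently with probability $p=1/(2\sqrt D)$, and discard all vertices of fully selected edges. The result is an independent set, and it contains a given vertex of $Z$ with probability at least $p(1-Dp^2)\geqslant p/2$. Therefore
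\[
\sum_{x\in Z}d(x)\leqslant8\sqrt D\,\kappa(H).
\]
Taking $D=\kappa(H)$ we get $|E(H)|=O(\sigma^3)$. Taking $D=\sigma^{7/4}$ we see that deleting $Z$ costs $o(\sigma^3)$ edges.

After this deletion $O(\sigma^{5/4})$ vertices remain, and every independent set has $O(\sigma^{1/4})$ of them. Hence only $O(\sigma^{7/4})$ remaining edges meet a given independent set twice, and its degree sum is at most $(1+o(1))\sigma^2$. Multiplying $\sigma$ by $1+o(1)$, we may assume that all these sums are at most $\sigma^2$. Any two vertices form an independent set, so at most one vertex has degree above $\sigma^2/2$. Delete it, and then delete the isolated vertices. It suffices to prove Theorem~\ref{cover} for the resulting $3$-graph, which we again call $H=(V,E)$.

Put
\[
w_x=\frac{2d(x)}{\sigma^2},\qquad c_{xy}=\frac{d(x,y)}\sigma,\qquad\Delta=\max_xw_x,\qquad T=\frac{6|E|}{\sigma^3},
\]
and write $\int_Uf$ for $\sigma^{-1}\sum_{u\in U}f(u)$. Then $1-o(1)\leqslant T=O(1)$ and
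\[
0<w_x\leqslant1,\qquad \int_Vw_u=T,\qquad\int_Vc_{xu}=w_x,\qquad w(I)\leqslant2\ \text{ for independent }I.
\]

We need two more lemmas. For an independent set $S$, let $U(S)$ be the set of $u\notin S$ such that $S\cup\{u\}$ is independent. For $\beta\geqslant0$ define
\[
C_S(u)=\sum_{x\in S}c_{xu},\qquad F_\beta(S)=\int_{U(S)}\bigl(w_u-\beta C_S(u)\bigr)_+,
\]
where $t_+=\max(t,0)$. Note that $F_\beta(S)$ is non-increasing in $\beta$.

\begin{lemma}\label{greedy}
Let $S$ be independent, $R=2-w(S)$, $\beta>0$ and $4\beta^2\leqslant R$. Then
\begin{itemize}
\item[(a)] $F_\beta(S)\leqslant R^2/(4\beta)+R/\sigma$;
\item[(b)] $F_\beta(S)\leqslant\beta(R-D)+RD/(4\beta)+R/\sigma$ for every $D\geqslant\max(\Delta,4\beta^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $R\leqslant D$ part (b) follows from (a), since the two bounds differ by $(D-R)(R/(4\beta)-\beta)\geqslant0$. So in (b) we assume $R>D$. Both parts are proved by induction on $|U(S)|$, and both are clear if $F_\beta(S)=0$.

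Otherwise choose $z\in U(S)$ maximizing $w_z-\beta C_S(z)$; the maximum is positive. Put $w=w_z$, $S'=S\cup\{z\}$ and $R'=R-w\geqslant0$. Every vertex of $U(S)\setminus U(S')$ other than $z$ forms an edge with $z$ and a vertex of $S$. Thus $|U(S)\setminus U(S')|\leqslant\sigma C_S(z)+1$, and this set contributes at most
\[
\bigl(w-\beta C_S(z)\bigr)\bigl(C_S(z)+1/\sigma\bigr)\leqslant\frac{w^2}{4\beta}+\frac w\sigma
\]
to $F_\beta(S)$. For $0\leqslant\beta'\leqslant\beta$ we have $w_u-\beta C_S(u)\leqslant w_u-\beta'C_{S'}(u)+\beta'c_{zu}$. Hence
\begin{equation}\label{step}
F_\beta(S)\leqslant\frac{w^2}{4\beta}+\beta'w+F_{\beta'}(S')+\frac w\sigma.
\end{equation}
The error terms add up to $w/\sigma+R'/\sigma=R/\sigma$, and we omit them below.

(a) If $R'=0$, then $U(S')$ is empty and we take $\beta'=0$. Otherwise take $\beta'=\beta R'/R$, so that $4\beta'^2\leqslant R'$. By induction and the inequality $\beta/R\leqslant1/(4\beta)$, the right side of~\eqref{step} is at most
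\[
\frac{w^2+wR'+RR'}{4\beta}=\frac{R^2}{4\beta}.
\]

(b) If $R'\geqslant D$, take $\beta'=\beta$ and use induction together with $w^2\leqslant wD$. Otherwise $0<R'<D$. Take $\beta'=\beta R'/D$, so that $4\beta'^2\leqslant R'$. By (a), the right side of~\eqref{step} is at most
\[
\frac{w^2}{4\beta}+\frac{\beta wR'}D+\frac{R'D}{4\beta}=\beta(R-D)+\frac{RD}{4\beta}-(D-w)\Bigl(\frac w{4\beta}-\frac{\beta(D-R')}D\Bigr).
\]
The last product is non-negative, because $D-R'<w\leqslant D$ and $\beta/D\leqslant1/(4\beta)$.
\end{proof}

\begin{lemma}\label{light}
Fix $t>0$ and put $\lambda=\frac34\sqrt t$. Let $x$ be a vertex of weight $\Delta$.
\begin{itemize}
\item[(a)] If $\Delta\leqslant t$, then $T\leqslant2\lambda+o(1)$.
\item[(b)] If $w_u-t\leqslant\frac23c_{xu}$ for all $u\ne x$, then $T\leqslant\lambda(2-\Delta)+\max\bigl(\frac23,\lambda+\frac13\bigr)\Delta+o(1)$.
\end{itemize}
\end{lemma}

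\begin{proof}
Apply Lemma~\ref{poly} to $H-x$ and the graph $G$ of pairs that form an edge with $x$, taking
\[
p_u=\frac{\rho_u}\sigma,\qquad\rho_u=\frac{2\sqrt t}{\max(w_u,t)}.
\]
The resulting set remains independent when $x$ is added, so $Q(p)\leqslant2-\Delta$. We have $\sum w_up_u^2=O(1/\sigma)$. By the AM--GM inequality, the two edge sums in $Q$, with their coefficients $\frac12$, are at most $\frac14\sum w_up_u^2d(x,u)$ and $\frac16\sum w_up_u^3d(u)$. Therefore
\begin{equation}\label{phi}
\int_{V\setminus\{x\}}\varphi_u\leqslant2-\Delta+o(1),\qquad\text{where}\quad\varphi_u=w_u\rho_u-\frac14w_u\rho_u^2c_{xu}-\frac1{12}w_u^2\rho_u^3.
\end{equation}
If $w_u\leqslant t$, then
\[
w_u-\lambda\varphi_u=-\frac{w_u}2+\frac{w_u^2}{2t}+\lambda\frac{w_u}tc_{xu}\leqslant\lambda c_{xu}.
\]
If $w_u>t$, put $q=t/w_u\in(0,1)$. Under the hypothesis of (b),
\[
w_u-\lambda\varphi_u=(w_u-t)\Bigl(1-\frac q2\Bigr)+\lambda qc_{xu}\leqslant\Bigl(\frac23-\frac q3+\lambda q\Bigr)c_{xu}\leqslant\max\Bigl(\frac23,\lambda+\frac13\Bigr)c_{xu}.
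\]
Both parts follow by summing over $u\ne x$ and using~\eqref{phi} and $\int_Vc_{xu}=\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cover}]
Choose distinct vertices $x,y$ that maximize
\[
\Phi=w_x+w_y-\tfrac23c_{xy}.
\]
Put $S=\{x,y\}$, $c=c_{xy}$, $C=C_S$ and $R=2-w(S)=2-\Phi-\frac23c$. Let $A$ be the set of vertices that form an edge with $x$ and $y$. Then $|A|=c\sigma$, and $V$ is the disjoint union of $S$, $A$ and $U(S)$. We will show that $A$ is the required set.

Since $\int_VC=2-R$, for every $\beta\geqslant0$ we have
\begin{equation}\label{main}
T\leqslant\beta(2-R)+\int_A\bigl(w_u-\beta C(u)\bigr)+F_\beta(S)+\frac2\sigma.
\end{equation}
For $u\in A$, compare the pairs $ux$ and $uy$ with the maximizing pair and average the two inequalities. This gives
\begin{equation}\label{swap}
w_u-\frac13C(u)\leqslant\frac\Phi2-\frac c3=1-\frac R2-\frac{2c}3.
\end{equation}
Passing to subsequences, we may assume that $\Delta$ tends to a limit $\Delta_0\leqslant 1$ and that one of the following cases holds throughout.

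\medskip
\textit{Case 1: $R\geqslant4/9$.} We show that this is impossible. Since $T\geqslant1-o(1)$, Lemma~\ref{light}(a) gives $\Delta_0\geqslant4/9$.

Put $h=\Phi-\Delta$, so that $h\leqslant\Delta$. By the maximality of $\Phi$, the hypothesis of Lemma~\ref{light}(b) holds at a vertex of weight $\Delta$ whenever $t\geqslant h$. With $\Delta_0$ in place of $\Delta$, the bound in that lemma strictly increases with $t$. It equals $1$ at $t=\frac49(1-\Delta_0/3)^2$, where $\lambda=\frac12-\frac{\Delta_0}6\geqslant\frac13$. Therefore
\begin{equation}\label{h}
h\geqslant\frac49\Bigl(1-\frac\Delta3\Bigr)^2-o(1)\geqslant\frac5{12}-\frac29\Delta-o(1);
\end{equation}
the last step drops the square $(\frac16-\frac29\Delta)^2$.

Now use~\eqref{main} with $\beta=1/3$, together with~\eqref{swap} and Lemma~\ref{greedy}(b) for $D=\max(\Delta,4/9)=\Delta+o(1)$:
\begin{align*}
T&\leqslant\frac{2-R}3+c\Bigl(\frac\Phi2-\frac c3\Bigr)+\frac{R-\Delta}3+\frac34R\Delta+o(1)\\
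&=\frac{2-\Delta}3+\frac34\Delta(2-\Delta-h)+\frac{ch}2-\frac{c^2}3+o(1)\\
&\leqslant\frac{2-\Delta}3+\frac34\Delta(2-\Delta-h)+\frac3{16}h^2+o(1).
\end{align*}
The last expression decreases in $h$ for $h\leqslant2\Delta$. Substituting~\eqref{h}, we obtain
\[
T\leqslant\frac{179}{256}+\frac{59}{72}\Delta-\frac{31}{54}\Delta^2+o(1).
\]
The maximum of this quadratic polynomial is $0.9916\ldots<1$, a contradiction.

\medskip
\textit{Case 2: $R<4/9$.} Take $\beta=1/4$. For $u\in A$, the inequalities $w_u\leqslant1$ and~\eqref{swap} give
\[
w_u-\frac14C(u)=\frac14w_u+\frac34\Bigl(w_u-\frac13C(u)\Bigr)\leqslant1-\frac38R-\frac c2.
\]
If $R\geqslant1/4$, then $F_{1/4}(S)\leqslant R^2+o(1)$ by Lemma~\ref{greedy}(a). For every $R$ the same lemma gives
\begin{equation}\label{smallR}
F_{\sqrt R/2}(S)\leqslant\tfrac12R^{3/2}+o(1)
\end{equation}
(for $R=0$ the set $U(S)$ is empty). For $R<1/4$ this also bounds $F_{1/4}(S)$. In both situations $F_{1/4}(S)\leqslant\frac49R+o(1)$. Hence~\eqref{main} yields
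\begin{align*}
T&\leqslant\frac{2-R}4+c\Bigl(1-\frac38R-\frac c2\Bigr)+\frac49R+o(1)\\
&=1-\frac{13}{72}R+\frac9{128}R^2-\frac12\Bigl(c-1+\frac38R\Bigr)^2+o(1)\\
&\leqslant1-\frac R7-\frac12\Bigl(c-1+\frac38R\Bigr)^2+o(1).
\end{align*}
Thus $T\to1$, $R\to0$ and $c\to1$. In particular $|A|=(1+o(1))\sigma$. Finally, by~\eqref{smallR},
\[
\int_{U(S)}w_u\leqslant\frac{\sqrt R}2\int_VC+F_{\sqrt R/2}(S)=o(1).
\]
So the degrees of the vertices outside $A$ sum to $o(\sigma^3)$.
\end{proof}

We can now evaluate the limit.

\begin{theorem}\label{limit}
$L_3=4/3$.
\end{theorem}

\begin{proof}
Complete $3$-graphs give $L_3\leqslant4/3$. Take the $3$-graphs from~\eqref{extremal} and put $\sigma=\sqrt{3L_3}\,r$. Then $\kappa(H)\leqslant(1+o(1))\sigma^2$ and $6|E(H)|/\sigma^3\to2/\sqrt{3L_3}\geqslant1$. By Theorem~\ref{cover} this limit equals $1$.
\end{proof}

\section{List colorings}

In this section we prove two theorems.

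\begin{theorem}\label{same}
$L_n^c=L_n$ for every $n\geqslant2$.
\end{theorem}

\begin{theorem}\label{exact}
For all sufficiently large $r$, a $3$-graph with list chromatic number above $r$ has at least $\binom{2r+1}3$ edges. Equality holds only for the complete $3$-graph on $2r+1$ vertices, possibly with isolated vertices added. In particular,
\[
m(3,r)=m_c(3,r)=\binom{2r+1}3.
\]
\end{theorem}

Both rest on the following lemma. As in~\cite{CP}, the colors are distributed at random among sets of vertices. Here only a small fraction of the colors is used, so that few of them are wasted.

\begin{lemma}\label{batch}
Fix $n$ and $\gamma>0$. For infinitely many $r$, let $H$ be an $n$-graph with list chromatic number above $r$ and with $(L_n^c+o(1))r^n$ edges. Then every union of at most $\gamma r$ independent sets of $H$ meets at most $(n\gamma L_n^c+o(1))r^n$ edges.
\end{lemma}

\begin{proof}
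We may assume that there are no isolated vertices, so $|V|=O(r^n)$. Fix lists of size $r$ that admit no proper coloring. Let $I_1,\dots,I_q$ be disjoint independent sets with $1\leqslant q\leqslant\gamma r$, and let their union meet $X$ edges.

Fix $\delta\in(0,1)$. Independently for each color, give it the label $j$ with probability $\delta/q$ for each $j=1,\dots,q$, and no label with probability $1-\delta$. Color a vertex of $I_j$ if its list has a color labelled $j$, using such a color. This partial coloring is proper. Each vertex of the union is colored with probability $1-(1-\delta/q)^r\geqslant1-e^{-\delta/\gamma}$. So the expected number of edges with no colored vertex is at most $|E(H)|-(1-e^{-\delta/\gamma})X$.

By the Chernoff bound, with probability $1-o(1)$ every list has at least $r'=\lfloor(1-\delta)r-r^{2/3}\rfloor$ unlabelled colors. The uncolored vertices cannot be properly colored with these, so in that event they span at least $m_c(n,r')$ edges. Hence
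\[
(1-e^{-\delta/\gamma})X\leqslant\bigl(1-(1-\delta)^n+o(1)\bigr)L_n^cr^n.
\]
Let $r\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{same}]
Let $H$ have $N=m_c(n,r)$ edges and list chromatic number above $r$. Applying Lemma~\ref{batch} to one vertex with arbitrarily small $\gamma$, we see that the maximal degree is $o(N)$.

Fix $\varepsilon\in(0,1)$, and put each vertex into a set $W$ independently with probability $\varepsilon$. The number of edges inside $W$ and the number of edges meeting $W$ both have variance $o(N^2)$. So some $W$ contains $(\varepsilon^n+o(1))N$ edges and meets $(1-(1-\varepsilon)^n+o(1))N$ edges.

Fix $\gamma>\varepsilon(L_n^c/L_n)^{1/n}$. For large $r$ the set $W$ contains fewer than $m(n,\lfloor\gamma r\rfloor)$ edges, so it is a union of at most $\gamma r$ independent sets. Lemma~\ref{batch} gives $1-(1-\varepsilon)^n\leqslant n\gamma$. Thus
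\[
1-(1-\varepsilon)^n\leqslant n\varepsilon\,(L_n^c/L_n)^{1/n}.
\]
Letting $\varepsilon\to0$ we get $L_n^c\geqslant L_n$. The reverse inequality is trivial.
\end{proof}

Write $K_{2r+1}$ for the complete $3$-graph on $2r+1$ vertices.

\begin{lemma}\label{stab}
Let $r$ be sufficiently large. Let $H$ be a $3$-graph with at most $\binom{2r+1}3$ edges that does not contain $K_{2r+1}$. Suppose that $H$ has no proper coloring from some lists $L(v)$ of size $r$. Then there is an independent set that meets at least $4r^2$ edges and whose lists have a common color.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for infinitely many $r$, and remove their isolated vertices. All degrees are below $4r^2$. By Theorems~\ref{limit} and~\ref{same}, $L_3^c=4/3$ and $|E(H)|=(4/3+o(1))r^3$. We will color $H$ from its lists.

\medskip
\textit{Step 1: $H$ is almost complete.} Fix a small $\gamma>0$. Delete, $\lfloor\gamma r\rfloor$ times in succession, an independent set that meets as many remaining edges as possible. By Lemma~\ref{batch}, at most $(4\gamma+o(1))r^3$ edges are lost. So one of the intermediate $3$-graphs $H'$ satisfies
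\[
\kappa(H')\leqslant(4+o(1))r^2,\qquad|E(H')|\geqslant(4/3-4\gamma-o(1))r^3.
\]
Let $\gamma$ tend to $0$ sufficiently slowly and apply Theorem~\ref{cover} with $\sigma=2r$. We obtain a set $A$ of $(2+o(1))r$ vertices that contains all but $o(r^3)$ edges of $H$.

Let $d_A(v)$ count the edges formed by $v$ and two other vertices of $A$. There is a set $A_0\subset A$ with $|A\setminus A_0|=o(r)$ such that $d_A(v)=(2+o(1))r^2$ uniformly for $v\in A_0$. Put $\varepsilon=10^{-6}$, and let $K$ be the set of vertices of degree at least $\varepsilon r^2$. Then $A_0\subset K$ and $|K\setminus A|=o(r)$. In particular $|K|=(2+o(1))r$.

\medskip
\textit{Step 2: $K$ can be colored from its lists with each color used at most twice.} Otherwise Hall's theorem gives a set $W\subset K$ with $|W|>2\,\bigl|\bigcup_{v\in W}L(v)\bigr|$. Then $|W|\geqslant2r+1$, so $W$ contains all but $o(r)$ vertices of $A_0$. Moreover, the lists of $W$ lie in a set of $(1+o(1))r$ colors, so any three of them have a common color. It suffices to find a non-edge triple in $W$ that meets at least $4r^2$ edges.

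Suppose first that $d_A(v)\geqslant\frac32r^2$ for all $v\in W$. The set $W$ contains a non-edge triple, since $H$ does not contain $K_{2r+1}$. This triple meets at least $\frac92r^2-O(r)$ edges.

Suppose next that $d_A(u)<\frac32r^2$ for some $u\in W$. Only $O(r^{1/2})$ vertices $x$ have $d(u,x)>r^{3/2}$. The other vertices of $(W\cap A_0)\setminus\{u\}$ form $(2+o(1))r^2$ pairs, and one of these pairs $xy$ does not form an edge with $u$. The triple $uxy$ meets at least
\[
(4-o(1))r^2+d(u)-2r^{3/2}\geqslant(4+\varepsilon-o(1))r^2
\]
edges. In both cases we have a contradiction.

\medskip
\textit{Step 3: leaving colors for the other vertices.} Every coloring as in Step~2 is proper on $K$. Call a color of $L(u)$ \textit{available} for $u\notin K$ unless it appears on two vertices of $K$ that form an edge with $u$. We claim that some such coloring leaves at least $r/200$ available colors to every $u\notin K$.

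Start with a coloring that minimizes the number $j$ of colors used twice. Name these colors $1,\dots,j$, and let the color $i$ appear on $a_i$ and $b_i$. If $j\leqslant0.9r$, the claim is clear. Otherwise $0.9r<j\leqslant(1+o(1))r$, and the total number of colors used is $|K|-j\leqslant(1.1+o(1))r$. By minimality, each list $L(b_i)$ consists of used colors. So it misses at most $0.11r$ of the colors $1,\dots,j$.

We will only permute the colors of the vertices $b_i$. Hence we may ignore any $u\notin K$ whose list has at least $0.1r$ colors outside $\{1,\dots,j\}$. The list of every other $u\notin K$ misses at most $0.11r$ of the colors $1,\dots,j$.

Repeat the following operation $\lceil r/100\rceil$ times. Choose uniformly an ordered pair $(i,i')$ of distinct indices, neither chosen before, such that $i\in L(b_{i'})$ and $i'\in L(b_i)$. Exchange the colors of $b_i$ and $b_{i'}$. At each step the number of candidate pairs is at least
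\[
j\,(j-1-2\cdot0.11r-2\cdot0.02r)\geqslant0.63rj.
\]
After the exchange, the color $i$ stays on $a_i$ and $b_{i'}$. It fails to be available for a given $u$ only if $i\notin L(u)$ or $ua_ib_{i'}$ is an edge. This happens for at most $0.11rj+\varepsilon r^2\leqslant0.12rj$ candidates. So each step, whatever the past, supplies a new available color for $u$ with probability at least $4/5$. By the Chernoff bound, $u$ gets fewer than $r/200$ such colors with probability $e^{-\Omega(r)}$. There are $O(r^3)$ vertices, and the claim follows.

\medskip
\textit{Step 4: completing the coloring.} Give each $u\notin K$ a uniformly random available color, independently. An edge with at most one vertex outside $K$ is not monochromatic. Any other edge is monochromatic with probability at most $(200/r)^2$. This event depends only on the colors of its vertices outside $K$, and these vertices lie in at most $3\varepsilon r^2$ edges in total. Since $e\cdot200^2\cdot3\varepsilon<1$, the Lov\'asz local lemma gives a proper coloring of $H$, a contradiction.
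\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
We use progressive induction in the sense of Simonovits~\cite{Sim}. Put
\[
g(r)=\binom{2r+1}3-m_c(3,r)\geqslant0.
\]
Call $r$ \textit{exceptional} if some $3$-graph with $m_c(3,r)$ edges and list chromatic number above $r$ does not contain $K_{2r+1}$. If $r$ is not exceptional, then $g(r)=0$ and the theorem holds for $r$.

Let $r$ be large and exceptional. Take such a $3$-graph, with lists of size $r$ that admit no proper coloring. Delete the independent set given by Lemma~\ref{stab}, and remove its common color from all lists. What remains still has no proper coloring from its lists. Therefore
\[
m_c(3,r)\geqslant m_c(3,r-1)+4r^2.
\]
Since $\binom{2r+1}3-\binom{2r-1}3=(2r-1)^2<4r^2$, we get $g(r)<g(r-1)$.

Thus the non-negative integers $g(r)$ are eventually non-increasing, and they strictly decrease at every large exceptional $r$. So only finitely many $r$ are exceptional.
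\end{proof}

\section{Large uniformity}

\begin{theorem}\label{large}
There is an absolute constant $C$ such that $n/17\leqslant L_n\leqslant Cn^2\ln n$ for all $n\geqslant2$.
\end{theorem}

\begin{proof}[Proof of the lower bound]
We use the deletion method (compare~\cite{Sp}), but sample a fixed number of vertices from each block of consecutive degrees. Take $H$ from~\eqref{extremal}, and put $N=|E(H)|$, $b=\lfloor n^2r/(n+1)\rfloor$ and $p=n/b$. Then
\begin{equation}\label{pk}
\kappa(H)\leqslant\Bigl(\frac{n^2}{n+1}+o(1)\Bigr)pN,\qquad p^nN\leqslant eL_n+o(1).
\end{equation}
Order the vertices by non-increasing degree and cut them into consecutive blocks of size $b$, adding isolated vertices if needed. Choose a uniformly random $n$-subset of each block, independently, and let $W$ be the union. Delete from $W$ the last vertex of every edge contained in $W$. This leaves an independent set $I$.

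Consider an edge with $n_i$ vertices in the $i$-th block and with its last vertex in the $k$-th block. Since $\sum n_i^2\geqslant n^2/k$, this edge lies in $W$ with probability
\[
\prod_i\prod_{j=0}^{n_i-1}\frac{n-j}{b-j}\leqslant(1+o(1))p^n\exp\Bigl(-\sum_i\frac{n_i(n_i-1)}{2n}\Bigr)\leqslant(1+o(1))p^n\exp\Bigl(\frac12-\frac n{2k}\Bigr).
\]
If $k\geqslant2$, its last vertex has degree at most $nN/((k-1)b)\leqslant2pN/k$. If $k=1$, that degree is at most $\kappa(H)\leqslant npN$. We have
\[
\frac2ke^{-n/(2k)}\leqslant\frac4{en},\qquad ne^{-n/2}\leqslant\frac{16}{e^2n}.
\]
So for large $r$ the product of the probability and the degree is at most $4p^{n+1}N/n$.

The expected degree sum of $W$ is $npN$. Two given vertices both lie in $W$ with probability at most $p^2$. Hence the expected number of edges meeting $I$ is at least
\[
npN-\frac4np^{n+1}N^2-\binom n2p^2N.
\]
Divide by $pN$, compare with~\eqref{pk} and let $r\to\infty$. We get $n-4eL_n/n\leqslant n^2/(n+1)$, that is,
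\[
L_n\geqslant\frac{n^2}{4e(n+1)}\geqslant\frac n{17}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound]
Following Frankl and R\"odl~\cite{FR} and Sidorenko~\cite{Sid97} (see also~\cite{LP}), we blow up a random Tur\'an system. Their construction adds every $n$-set with two vertices in one part, which requires exponentially many parts. We add only the $n$-sets that meet about $n/2$ parts or fewer, and then polynomially many parts suffice.

We may assume that $n$ is large. Put
\[
k=n^2,\qquad K=n^4,\qquad s=\lceil n/2\rceil,\qquad p=2k\ln K\Big/\binom kn.
\]
Select each $n$-subset of $\{1,\dots,K\}$ independently with probability $p$. Some $k$-set contains no selected set with probability at most $K^ke^{-2k\ln K}<1/2$. By Markov's inequality there is therefore an $n$-graph $F$ on $\{1,\dots,K\}$ with at most $2p\binom Kn$ edges and with no independent $k$-set.

Take $v=K\lceil r(k+n)/K\rceil$ vertices and split them into $K$ equal parts. Declare an $n$-set to be an edge if the parts that it meets form an edge of $F$, or if it meets at most $s$ parts.

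An independent set meets fewer than $k$ parts. Suppose that it has at least $k+n$ vertices, and choose one of them as a representative in each part that it meets. Take $\lfloor n/2\rfloor$ non-representatives together with the representatives of their parts, and extend this set to an $n$-subset of the independent set. This subset meets at most $s$ parts, so it is an edge, which is absurd. Thus independent sets have fewer than $k+n$ vertices, and there is no proper $r$-coloring.

The number of edges is at most
\[
\frac{v^n}{n!}\Bigl(2p+\binom Ks\Bigl(\frac sK\Bigr)^n\Bigr)\leqslant\frac{v^n}{n!}\bigl(2p+e^nn^{-3(n-1)/2}\bigr).
\]
Letting $r\to\infty$ and using $k+n\leqslant2n^2$ and $n!\geqslant(n/e)^n$ in the second term, we obtain
\[
L_n\leqslant16n^2\ln n\Bigl(\frac{n+1}{n-1}\Bigr)^n+(2e^2)^nn^{-(n-3)/2}=O(n^2\ln n).\qedhere
\]
\end{proof}

\section{Further questions}

\begin{itemize}
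\item We have not determined the order of growth of $L_n$: the bounds in Theorem~\ref{large} differ by a factor of order $n\ln n$. The value of $L_4$ is also unknown.

\item We have not computed an explicit threshold in Theorem~\ref{exact}. Does $m(3,r)=\binom{2r+1}3$ hold for every $r\geqslant3$?

\item For $n\geqslant4$, Theorem~\ref{same} gives only $m(n,r)-m_c(n,r)=o(r^n)$. Is this difference zero for all large $r$?
\end{itemize}

\end{document}
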